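\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\DeclareMathOperator{\diag}{diag}
\newcommand{\E}{\mathbb{E}}

\begin{document}

\title{Hadamard matrices of order $2^{O(\log^* n)}\,n$ exist}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{05B20, 05B30, 11B13}

\begin{abstract}
For every positive integer $n$ we obtain a Hadamard matrix of order
$2^tn$, made of circulant blocks of order $n$, where $t=O(\log^*n)$ and
$\log^*$ is the iterated logarithm.
\end{abstract}

\maketitle

A square matrix $A$ of order $m$ with entries $\pm1$ is a Hadamard matrix
if $AA^T=mI_m$. Such a matrix is conjectured to exist whenever $4$ divides
$m$. An up-to-date account of the known constructions is given in
\cite{EKLO}. All our logarithms are to the base $2$, and $\log^*x$ is the
least $k\ge1$ such that $k$ applications of $\log$ take $x$ to a number
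$\le1$.

In 2007 Djokovi\'c \cite{DZ} settled the order $764=4\cdot191$ by means of
four circulants of order $191$. Since the work of Alp\"oge, Voinov and
Reynolds-Haertle in 2026, no order below $2000$ is open (see \cite{EKLO}).
For a general $n$, however, one has to replace the factor $4$ by a larger
power $2^t$. Seberry \cite{SW} showed that $t$ can be taken to be about
$2\log n$. The coefficient was lowered by Craigen \cite{Cr} and others,
and Du and Jiang \cite{DJ} reached $t=6\lfloor\frac1{40}\log n\rfloor+10$.
The best bound that we have seen is $t=o(\log n)$. It is contained in the
proof of Lemma 2 of Young \cite{Yo}, who draws on preprints of Mark
\cite{Ma} and Kolpakov \cite{Ko}; these two we know only through
\cite{Yo}. In \cite{Cr,DJ,Yo} the exponent is proportional to the number
of terms in a sum of Golay numbers or similar lengths. Only
$(\log n)^{O(1)}$ such lengths lie below $n$, so for most $n$ that method
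needs $t\gg\log n/\log\log n$. In this note we prove the following.

\begin{theorem}
There is an absolute constant $C$ such that, for all integers $n\ge1$ and
$t\ge C\log^*n$, there exists a Hadamard matrix of order $2^tn$. It can be
chosen to be a $2^t\times2^t$ array of circulant blocks of order $n$.
\end{theorem}

The factor $2^{C\log^*n}$ grows more slowly than any fixed iterate
$\log\log\cdots\log n$. It follows that the gaps between Hadamard orders
up to $x$ are at most $2^{O(\log^*x)}$, and that there are at least
$x/2^{O(\log^*x)}$ such orders. The count obtained by de Launey and Gordon
\cite{LG} is $x/(\log x)^{1-o(1)}$. We have not computed $C$, and we make
no claim about the $95$ orders up to $10\,000$ listed as open in
\cite{EKLO}.

The proof uses two constructions with polynomial matrices. The first
multiplies their lengths without increasing their size, and the second
adds their lengths. We then show that every $n$ can be reached by long
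products and very few layers of additions.

\medskip

For a matrix $U$ over $\mathbb Z[z^{1/2},z^{-1/2}]$ write
$U^*(z)=U(z^{-1})^T$. A \emph{sign matrix} is a matrix with entries
$\pm1$. By a \emph{code} of size $N$ and length $n$ we mean a polynomial
\[ U(z)=U_0+U_1z+\cdots+U_{n-1}z^{n-1},\qquad UU^*=nNI_N, \]
whose coefficients are sign matrices of order $N$. (These are the binary
complete complementary codes.) Denote by $F(N)$ the set of lengths of
codes of size $N$, and put
$H_2=\left(\begin{smallmatrix}1&1\\1&-1\end{smallmatrix}\right)$.
The codes $H_2$ and $H_2\otimes U$ show that $1\in F(2)$ and
$F(N)\subseteq F(2N)$. Our aim is to prove that $n\in F(2^t)$ for some
$t=O(\log^*n)$.

The first construction is the known paraunitary product; see \cite{WMGX}
and the references there.

\begin{lemma}\label{prod}
If $N$ is even and $m,n\in F(N)$, then $2m\in F(N)$ and $Nmn\in F(N)$.
\end{lemma}

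\begin{proof}
Let $U,V$ be codes of size $N$ and lengths $m,n$, and let
$\Lambda(z)=\diag(1,z,\ldots,z^{N-1})$. Consider
\[ U(z)\left(I_{N/2}\otimes
\begin{pmatrix}1&1\\z^m&-z^m\end{pmatrix}\right)
\quad\text{and}\quad U(z)\Lambda(z^m)V(z^{mN}). \]
When an entry is expanded, each exponent less than $2m$, respectively
$Nmn$, occurs exactly once, with coefficient $\pm1$. Each factor times its
adjoint is a scalar matrix, and the scalars multiply to $2mN$,
respectively $mnN^2$.
\end{proof}

In the second construction we follow Craigen's idea \cite{Cr} of combining
pieces with disjoint symmetric supports. Our pieces are arbitrary codes
rather than Golay pairs, and they are made to anticommute by the usual
Jordan--Wigner products.

\begin{lemma}\label{sum}
Let $c,r\ge0$ be integers, not both zero, and let $d_i\ge1$ and
$n_i\in F(2^{2d_i-1})$ for $1\le i\le r$. Then
\[ n=c+\sum_{i=1}^r2^{4d_i-1}n_i \]
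belongs to $F(4^{\lfloor c/2\rfloor+d_1+\cdots+d_r})$.
\end{lemma}

\begin{proof}
For $d\ge1$ and a matrix $A$ of order $4^d$ put
\[ \Phi(A)=2^{-d}HA\Delta H,\qquad H=H_2^{\otimes2d},\quad
\Delta=\diag(1,1,1,-1)^{\otimes d}. \]
Then $\Phi(A\otimes A')=\Phi(A)\otimes\Phi(A')$ and
$\Phi(A)\Phi(A)^*=HAA^*H$. Call $A$ \emph{good} if $\Phi(A)$ is a sign
matrix. Kronecker products of good matrices are good. Let
$G=\diag(1,-1)$, let $\Gamma=G\otimes I$ have order $4^d$, and let
$e_{ab}$ denote the matrix units. The following matrices are good.
\begin{itemize}
\item[(a)] $I$ and $\Gamma$. It suffices to take $d=1$. Each entry of
$H\Delta H$ and of $H\Gamma\Delta H$ is then a sum of four signs whose
product is $-1$, and so it is $\pm2$.
\item[(b)] $\pm2^de_{ab}$. Up to sign, its image is a column of $H$ times
a row of $\Delta H$.
\item[(c)] $e_{12}\otimes H_2$ and $e_{21}\otimes H_2$, of order $4$.
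Their images are $H_2e_{12}H_2\otimes GH_2$ and $H_2e_{21}H_2\otimes H_2$.
\end{itemize}

Let $k=r+\lfloor c/2\rfloor$ and $\varepsilon=c-2\lfloor c/2\rfloor$.
For $i\le r$ take a code $U$ of size $N=2^{2d_i-1}$ and length $n_i$, and
set
\[ E_i=2^{d_i}\Lambda(z^{n_i})U(z)\Lambda(z^{n_iN}),\qquad
\ell_i=N^2n_i. \]
This polynomial has degree $\ell_i-1$, and each of its $\ell_i$
coefficients is $\pm2^{d_i}$ times a matrix unit. For $r<i\le k$ set
$E_i=H_2$ and $d_i=\ell_i=1$. In both cases
$E_iE_i^*=E_i^*E_i=2\ell_iI$, and we have
$n=\varepsilon+2\sum_{i\le k}\ell_i$. Define
\[ Q_i=\begin{pmatrix}0&z^{s_i}E_i\\z^{-s_i}E_i^*&0\end{pmatrix},\qquad
s_i=\frac{1+\varepsilon}2+\ell_1+\cdots+\ell_{i-1}. \]
Then $Q_i^*=Q_i$, $Q_i^2=2\ell_iI$ and $\Gamma Q_i=-Q_i\Gamma$. Form
\[ Q=\varepsilon\,\Gamma\otimes\cdots\otimes\Gamma+
\sum_{i=1}^k\Gamma\otimes\cdots\otimes\Gamma\otimes Q_i\otimes
I\otimes\cdots\otimes I, \]
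where each product has $k$ factors, the $j$th of order $4^{d_j}$, and
$Q_i$ stands in the $i$th place. The summands are self-adjoint and
anticommute in pairs, whence $QQ^*=nI$. Their sets of exponents partition
$\{-\frac{n-1}2,-\frac{n-3}2,\ldots,\frac{n-1}2\}$, and by (a)--(c) the
coefficient at each of these exponents is good. Hence $z^{(n-1)/2}\Phi(Q)$
is the required code.
\end{proof}

For $d\ge1$ let $M_d$ be the multiplicative monoid generated by $2$ and by
all numbers $2^{2j-1}n$ with $1\le j\le d$ and $n\in F(2^{2j-1})$. Thus
$M_1\subseteq M_2\subseteq\cdots$. Starting from $1\in F(2)$ and
multiplying by the generators in order of increasing $j$, we see from
Lemma \ref{prod} that
\begin{equation}\label{MF}
M_d\subseteq F(2^{2d-1}).
\end{equation}
If $r\ge1$, $a_1,\ldots,a_r\in M_d$ and $c\in\{0,1\}$, then Lemma
\ref{sum} with $n_i=2a_i$ gives
\begin{equation}\label{rule}
2^{2rd+1}\bigl(c+2^{4d}(a_1+\cdots+a_r)\bigr)\in M_{rd+1}.
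\end{equation}
For $r=1$ the index rises only by one. We use this to show that the
monoids grow very quickly.

\begin{lemma}\label{large}
Fix $\eta>0$. For all sufficiently large $X$ there is
$d=O_\eta(\log^*X)$ such that $|M_d\cap[1,X]|\ge X^{1-\eta}$.
\end{lemma}

\begin{proof}
Put $\delta_d(L)=L^{-1}\log|M_d\cap[1,2^L]|$, a number in $[0,1]$. We
first find $d(L)\ge2$ such that
\begin{equation}\label{base}
d(L)=o(L),\qquad \delta_{d(L)}(L)\to1\qquad(L\to\infty),
\end{equation}
by the greedy argument used for Golay numbers in \cite{Yo}. By
\eqref{rule}, $M_2$ contains $8(1+2^j)$ for all $j\ge4$. In particular it
contains $136$ as well as $2$. As $\log136$ is irrational, the ratio of
consecutive elements of $M_2$ tends to $1$. So, for each $\gamma\in(0,1)$,
greedy subtraction writes every positive integer $m\le2^L$ as a sum of at
most $L/\log(1/\gamma)+O_\gamma(1)$ elements of $M_2$. Thus $r=o(L)$ terms
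suffice, and \eqref{rule} gives $2^{4r+9}m\in M_{2r+1}$ for all these $m$.
This proves \eqref{base}.

Next let $L$ be large, $\lambda=(\log L)^8$ and $2\le d\le\lambda$. We
claim that
\begin{equation}\label{step}
\delta_{d+1}(L)\ge\delta_d(\lambda)-O(\lambda^{-1/8}+d/\lambda),
\end{equation}
with an absolute implied constant. Now put
$r=\lfloor\lambda^{1/4}\rfloor$, and call a prime \emph{small} if it is at
most $2^r$. Let $A\subseteq M_2$ consist of the products
$\prod_{j\in J}8(1+2^j)$, where $J\subseteq\{4,\ldots,r+3\}$. They are at
most $2^{2r^2}$. Different sets $J$ give different odd parts: cancel the
factors common to both sets and reduce modulo $2^{j+1}$, where $j$ is the
least remaining index. Hence $|A|=2^r$.

Fix $w\in W=M_d\cap[1,2^\lambda]$, choose $u,u'\in A$ uniformly and
independently, and set
\[ b=1+2^{4d}wuu'\le2^{6\lambda}. \]
A prime $p$ dividing $2w$ does not divide $b$. For any other prime, the
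condition $p\mid b$ prescribes a nonzero residue of $uu'$ modulo $p$. In
both cases
\[ \Pr(p\mid b)\le\sum_{y\bmod p}\Pr(u\equiv y)^2=\Pr(p\mid u-u'), \]
by the Cauchy--Schwarz inequality. We sum over $p$ as in Gallagher's
larger sieve \cite{Ga}. Separating the event $u=u'$ and using
$\prod_{p\le y}p\le4^y$, we get
\[ \E\sum_{p\text{ small},\ p\mid b}\log p\le
\E\sum_{p\text{ small},\ p\mid u-u'}\log p\le2r^2+2. \]
For each $w$ we can therefore fix $u,u'$ so that the product of the
distinct small primes dividing $b$ is at most $2^{2r^2+2}$.

Write $b=sg$, where $s$ has only small prime factors and $g$ has none. The
number $s$ has at most $2r^2+2$ distinct prime factors, each with exponent
at most $6\lambda$. So there are at most $(12\lambda)^{2r^2+2}$
possibilities for $s$. Since $(g,s,u,u')$ determines $w$, at least
$|W|\,2^{-O(\sqrt\lambda\log\lambda)}$ values of $g$ occur. Let $B$
contain one number $b$ for each of these values.

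By \eqref{rule}, the numbers $2^{2d+1}b$ with $b\in B$ lie in
$M_{d+1}\cap[1,2^\mu]$, where $\mu=\lambda+6d+4\sqrt\lambda+2$. A product
of $k=\lfloor L/\mu\rfloor$ of them lies in $M_{d+1}\cap[1,2^L]$. It
determines the corresponding product $g_1\cdots g_k$, which has at most
$6\lambda k/r$ prime factors counted with multiplicity. As
$\log k\le\lambda^{1/8}$, it therefore arises from at most
$k^{6\lambda k/r}=2^{O(k\lambda^{7/8})}$ elements of $B^k$. Consequently
\[ L\,\delta_{d+1}(L)\ge
k\bigl(\lambda\,\delta_d(\lambda)-O(\lambda^{7/8})\bigr). \]
Since $1\ge k\lambda/L\ge1-O(d/\lambda+\lambda^{-1/2})$, this proves
\eqref{step}.

Finally, let $K$ be large in terms of $\eta$ and suppose that
$L_0=\log X\ge K$. Put $L_{i+1}=(\log L_i)^8$, and let $\nu$ be the least
index with $L_{\nu+1}<K$. Then $K\le L_\nu<2^{K^{1/8}}$ and
$L_i\ge2^{\nu-i}L_\nu$ for $i\le\nu$. Also $\nu=O(\log^*X)$, because
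$L_{i+2}\le\log L_i$ for $i\le\nu-2$. Apply \eqref{step} with
$\lambda=L_i$ and $d=d(L_\nu)+\nu-i$, for $i=\nu,\ldots,1$. The errors add
up to
\[ O\bigl(L_\nu^{-1/8}+d(L_\nu)/L_\nu\bigr). \]
By \eqref{base} and the choice of $K$, we obtain $\delta_d(L_0)\ge1-\eta$
for $d=d(L_\nu)+\nu=O_\eta(\log^*X)$.
\end{proof}

We need large sets that also lie in a short interval and are seldom
divisible by any given number.

\begin{lemma}\label{sets}
For all sufficiently large $Y$ there are $d=O(\log^*Y)$ and a set $B$ of
positive integers, with least element $Z$, such that:
\begin{itemize}
\item[(i)] $2^{2d+1}b\in M_{d+1}$ for all $b\in B$;
\item[(ii)] $B\subseteq[Z,(1+1/\log Y)Z]$ and
$Y^{0.999}\le|B|\le Z\le Y^{1.001}$;
\item[(iii)] no element of $B$ has a prime factor $\le\sqrt{\log Y}$;
\item[(iv)] each integer $f\ge1$ divides at most $|B|/\sqrt f$ elements of
$B$.
\end{itemize}
\end{lemma}

\begin{proof}
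Write $e(\theta)=\exp(2\pi i\theta)$. For a large prime $p$, Lemma
\ref{large} gives $d=O(\log^*p)$ such that $S=M_d\cap[1,p]$ has more than
$p^{5/6}$ elements. If $p\nmid y$, then
$|\sum_{a,a'\in S}e(yaa'/p)|\le\sqrt p\,|S|$ by Cauchy--Schwarz and
Parseval. So the congruence $a_1a_2+a_3a_4+a_5a_6\equiv0\pmod p$ has at
least $|S|^6/p-p^{3/2}|S|^3>0$ solutions in $S$. By \eqref{rule},
$M_{3d+1}$ contains a multiple of $p$ not exceeding
$2^{10d+1}\cdot3p^2\le p^3$. For each of the finitely many other primes,
apply \eqref{rule} to $p=1+\cdots+1$. Taking products, we find that every
squarefree $P$ has a multiple $w=O(P^3)$ lying in some $M_d$ with
$d=O(\log^*P)$.

Let $\eta=10^{-5}$. The interval $[1,Y]$ is covered by $O(\log^2Y)$
intervals of the form $[y,(1+1/\log Y)y]$. By Lemma \ref{large}, one of
them contains a set $A_0\subseteq M_d\cap[1,Y]$ with
$|A_0|\ge Y^{1-2\eta}$ and $d=O(\log^*Y)$. Among all intersections $A$ of
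$A_0$ with a residue class to a modulus $g\le Y$, choose one that
maximizes $\sqrt g\,|A|$. From $|A_0|\le\sqrt g\,|A|\le2Y/\sqrt g$ we get
\[ g\le4Y^{4\eta},\qquad |A|\ge\tfrac12Y^{1-4\eta}. \]
Let $P$ be the product of the primes that divide $g$ or are at most
$\sqrt{\log Y}$, and take its multiple $w$ as above. After enlarging $d$,
still $O(\log^*Y)$, we have $w\in M_d$ and $2^{4d}w\le Y^{13\eta}$. Define
\[ B=\{1+2^{4d}wa:\ a\in A\}. \]
Then (i) follows from \eqref{rule}, and (iii) from $P\mid w$. The bounds
above, together with $|B|\le1+Z/\log Y\le Z$, give (ii).

If $f$ divides an element of $B$, then $f$ is prime to $2w$, and hence to
$g$. The $a\in A$ with $f\mid1+2^{4d}wa$ thus lie in one class modulo
$fg$. If $fg\le Y$, there are at most $|A|/\sqrt f$ of them by maximality.
If $fg>Y$, there is only one, and (iv) holds because $f\le2Z\le|B|^2$.
\end{proof}

We can now reach all integers, at the price of a power of $2$ that is
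still too large. We shall use two classical facts (see
\cite[Chapters 4 and 7]{Na}). If $\gcd(a,q)=1$, $|\alpha-a/q|\le q^{-2}$
and $Z\ge1$, then
\begin{equation}\label{vin}
\sum_{|k|\le Z}\min\bigl(2Z,\|\alpha k\|^{-1}\bigr)\ll
(Z/q+1)(Z+q)\log 2q,
\end{equation}
where $\|\cdot\|$ is the distance to the nearest integer. The other fact
is Schnirelmann's theorem: if $\kappa>0$ and a set of positive integers
has at least $\kappa y$ elements in $[1,y]$ for every integer $y\ge1$,
then every positive integer is a sum of $O_\kappa(1)$ of its elements.

\begin{lemma}\label{all}
There is an absolute constant $C_1\ge1$ with the following property. If
$x\ge4$, and $D\ge C_1\log^*x$ and $T\ge D\log\log x$ are integers, then
$2^Tm\in M_D$ for all positive integers $m\le x$.
\end{lemma}

\begin{proof}
Fix a large absolute constant $R$; implied constants may depend on it. Let
$1\le X\le x$ and $X_0=X$. As long as $X_j\ge R$, take the set $B_j$ and
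its least element $Z_j$ given by Lemma \ref{sets} for $Y_j=X_j^{2/5}$, and
put $X_{j+1}=X_j/Z_j^2$. By (ii),
\[ X_j^{0.19}\le X_{j+1}\le X_j^{1/4}. \]
The process ends with $1\le X_J<R$, where $J\le\log\log x$. Choose
$b_j,b_j'\in B_j$ uniformly and independently for $0\le j<J$, and set
\[ \xi=\prod_{j<J}b_jb_j'. \]
As $R$ is large, $\log Y_j\ge4^{J-j}$ and
$\prod_{j<J}(1+1/\log Y_j)^2\le2$. Therefore $X/R\le\xi\le2X$.

We first check that
\begin{equation}\label{div}
\Pr(f\mid\xi)\le f^{-1/4}\qquad(f\ge1).
\end{equation}
If $f\mid\xi$, then $f=\prod f_jf_j'$ with $f_j\mid b_j$ and
$f_j'\mid b_j'$. For a given factorization this has probability at most
$f^{-1/2}$, by (iv). By (iii), a prime $p$ can divide $f_jf_j'$ only if
$\log Y_j<p^2$. This holds for at most $\log p$ indices $j$, and for none
unless $p$ is so large that $2\log p\le p^{1/4}$. Each prime factor $p$ of
$f$ thus has at most $p^{1/4}$ possible places. So at most $f^{1/4}$
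factorizations can occur, and \eqref{div} follows.

For real $\theta$ define
\[ h=h(\theta)=\min_{q\ge1}\max(q,X\|q\theta\|). \]
By Dirichlet's theorem, $1\le h\le\sqrt X$. We claim that
\begin{equation}\label{decay}
|\E\,e(\theta\xi)|\ll h^{-1/16}.
\end{equation}
We may assume that $h$ is large in terms of $R$. Let $q$ attain the
minimum and let $a$ be an integer nearest to $q\theta$. By minimality,
$\gcd(a,q)=1$. Let $j$ be the largest index with $X_j\ge h^2$. Then $j<J$,
and we write $Y,B,Z$ for $Y_j,B_j,Z_j$. Since $X_j^{0.19}<h^2\le X_j$, we
have
\[ Y^{1/5}\le h\le Y^{5/4}. \]
The product $\rho=\xi/(b_jb_j')$ is independent of $b_j,b_j'$ and
satisfies $\rho\asymp X/Z^2$. Put $g=\gcd(\rho,q)$. As $q$ has
$O(h^{1/16})$ divisors, \eqref{div} gives $\Pr(g>\sqrt h)\ll h^{-1/16}$.
So it suffices to prove \eqref{decay} conditionally on a value of $\rho$
with $g\le\sqrt h$.

Put $\alpha=\rho\theta$, $q'=q/g$ and $a'=a\rho/g$. Then $\gcd(a',q')=1$
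and
\begin{equation}\label{height}
\max\bigl(q',Z^2|q'\alpha-a'|\bigr)\asymp h/g.
\end{equation}
Let $V=h^{1/4}$, so that $Y^{1/20}\le V\le Z$. Choose coprime $a_1,q_1$
with $1\le q_1\le Z^2/V$ and $|q_1\alpha-a_1|\le V/Z^2$. Suppose that
$q_1\le V$. Then
\[ |q_1a'-a_1q'|\le q'|q_1\alpha-a_1|+q_1|q'\alpha-a'|
\ll hV/Z^2\le Y^{-2/5}, \]
which forces $(a_1,q_1)=(a',q')$. Now \eqref{height} gives
$\sqrt h\le h/g\ll h^{1/4}$, a contradiction. Thus $V<q_1\le Z^2/V$.
Vinogradov's bilinear argument and \eqref{vin} yield
\begin{align*}
\Bigl|\sum_{b,b'\in B}e(\alpha bb')\Bigr|^2
&\le|B|\sum_{1\le y\le2Z}\Bigl|\sum_{b'\in B}e(\alpha yb')\Bigr|^2\\
&\le|B|^2\sum_{|k|\le Z}\min\bigl(2Z,\|\alpha k\|^{-1}\bigr)
\ll\frac{|B|^2Z^2\log Z}{V}.
\end{align*}
After division by $|B|^4$, the right side is
$\ll Y^{0.004}V^{-1}\log Y\ll V^{-1/2}=h^{-1/8}$. This proves
\eqref{decay}.

The set of $\theta\in[0,1]$ with $h(\theta)\le K$ has measure at most
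$2K^2/X$. Hence
\[ \int_0^1|\E\,e(\theta\xi)|^{34}\,d\theta\ll
\frac1X\sum_{K=1,2,4,\ldots}K^{2-34/16}\ll\frac1X. \]
By Parseval's identity the integral equals
$\sum_y\Pr(\xi_1+\cdots+\xi_{17}=y)^2$, where the $\xi_i$ are independent
copies of $\xi$. By Cauchy--Schwarz, $\xi_1+\cdots+\xi_{17}$ takes
$\gg X$ different values, and they all lie in $[1,34X]$.

Let $S$ be the set of all values of $\xi$, for all $X\in[1,x]$. It
contains $1$. The sums of at most $17$ elements of $S$, together with the
integers greater than $x$, satisfy the hypothesis of Schnirelmann's
theorem with an absolute $\kappa$. So every positive integer $m\le x$ is a
sum of $O(1)$ elements of $S$. By (i), there are $d=O(\log^*x)$ and
$t=O(d\log\log x)$ such that $2^ts\in M_{d+1}$ for all $s\in S$. One
application of \eqref{rule} completes the proof.
\end{proof}

It remains to remove the factor $\log\log x$. We do this by matching the
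low binary digits with a short product.

\begin{proof}[Proof of the Theorem]
We first show that $n\in F(2^t)$ for some $t=O(\log^*n)$. Lemma \ref{sum}
with $r=0$ handles any bounded range of $n$, so let $n$ be large. Put
$D=\lceil C_1\log^*n\rceil$ and write
\[ n=n_0+2^{5D+3}m,\qquad 0\le n_0<2^{5D+3}. \]
Let $\sigma=\lceil D\log\log n\rceil$ and define
\[ \sigma_0=D^2,\qquad
\sigma_{i+1}=\min\bigl(\sigma,\lfloor2^{\sqrt{\sigma_i}/2}\rfloor\bigr). \]
For large $s$, two applications of $s\mapsto\lfloor2^{\sqrt s/2}\rfloor$
give more than $2^s$. So the sequence increases until $\sigma_k=\sigma$,
where $k=O(D)$. For $i<k$ we have $2^{\sigma_{i+1}}\le n$ and
$\sigma_i-4D\ge\sigma_i/2\ge D\log\sigma_{i+1}$. Lemma \ref{all} therefore
gives $2^{\sigma_i-4D}a\in M_D$ for $1\le a\le2^{\sigma_{i+1}}$, and by
\eqref{rule},
\begin{equation}\label{factor}
2^{2D+1}(1+2^{\sigma_i}a)\in M_{D+1}\qquad(0\le a\le2^{\sigma_{i+1}}).
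\end{equation}

Put $v=(2D+1)k$, and let $m_1$ be the least nonnegative residue of $m-2^v$
modulo $2^{v+\sigma_0}$. Then $y=(m-m_1)/2^v$ is an integer congruent to
$1$ modulo $2^{\sigma_0}$. Since odd numbers are invertible modulo powers
of $2$, we can successively choose $0\le a_i<2^{\sigma_{i+1}-\sigma_i}$
such that
\[ (1+2^{\sigma_0}a_0)\cdots(1+2^{\sigma_i}a_i)\equiv y
\pmod{2^{\sigma_{i+1}}}\qquad(0\le i<k). \]
Let $m_2\le2^{k\sigma}$ be the product of all $k$ factors. Then
\[ m=m_1+2^vm_2+2^{v+\sigma}m_3 \]
for some integer $m_3$. The first two terms add up to at most
$2^{O(D^2\log\log n)}<m$, and so $1\le m_3\le n$.

The second term lies in $M_{D+1}$ by \eqref{factor}, and the third lies in
$M_D$ by Lemma \ref{all}. If $m_1\ne0$, apply Lemma \ref{all} with
$x=2^{v+\sigma_0}=2^{O(D^2)}$. It gives $2^Tm_1\in M_{D'}$ with
$D'=O(\log^*D)$ and $T=O(\log^*D\cdot\log D)$, and both of these are at
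most $D$. Thus $2^Dm$ is a sum of at most three elements of $M_{D+1}$.

By \eqref{MF}, it follows that $n-n_0$ is a sum of at most three numbers
$2^{4(D+1)-1}n_i$ with $n_i\in F(2^{2(D+1)-1})$. The binary expansion
writes $n_0$ as the sum of an integer $0\le c\le7$ and at most $5D$
numbers $8\cdot2^j$, and $2^j\in F(2)$. Lemma \ref{sum} now shows that
$n\in F(4^{8D+6})$.

Hence there is an absolute constant $C$ such that a code $U$ of size $2^t$
and length $n$ exists for all $n\ge1$ and $t\ge C\log^*n$. In each entry
of $U$, substitute for $z$ the cyclic shift matrix of order $n$, whose
inverse is its transpose. The entries become circulant sign matrices, and
the identity $UU^*=2^tnI$ says that the resulting array is a Hadamard
matrix of order $2^tn$.
\end{proof}

\end{document}
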